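\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,bm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\hd}{\hat d}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\Grad}{\bm{\nabla}}
\newcommand{\Lap}{\bm{\Delta}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\CD}{CD}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Div}{div}

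\title{A variational approach to Finsler Ricci limit spaces:\\
Cheeger--Colding's rectifiability theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the structure theorem of Cheeger, Colding and Naber to Finsler geometry,
where the isometric splitting theorem fails.
Consider a limit of Finsler manifolds, possibly non-reversible and collapsing,
with weighted Ricci curvature bounded below.
Assume that the tangent norms stay uniformly convex and smooth, with bounded Cartan tensor.
We prove that the limit is rectifiable, that its dimension is constant,
and that at almost every point the tangent cone is unique and is a normed space.
The splitting theorem is replaced by a Lipschitz estimate for geodesic homotheties
and by a length comparison which prevents minimal geodesics from turning.
As an application, compact Finsler manifolds with $\Ric_N\ge 0$, $N<\infty$,
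have virtually abelian fundamental groups.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

This article determines the local structure, up to null sets, of the spaces that arise as limits of
Finsler manifolds with a lower Ricci curvature bound and uniformly regular tangent norms.

For Riemannian manifolds the answer is well known.
Cheeger and Colding \cite{CC1,CC2} proved that Ricci limit spaces are rectifiable,
with a unique Euclidean tangent cone almost everywhere.
Colding and Naber \cite{CN} proved that the dimension is the same at almost all points.
Null sets cannot be avoided: by \cite{HNW}, a limit may have no open subset that is a manifold.
The starting point of this theory is the almost splitting theorem \cite{CC1},
a quantitative form of the Cheeger--Gromoll theorem \cite{CG}.

The curvature-dimension condition $\CD(K,N)$ of Lott, Sturm and Villani \cite{LV,St2}
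extends lower Ricci curvature bounds to metric measure spaces.
It is satisfied by normed spaces, for which isometric splitting is false (see \cite{Vi}).
For the smaller class of $\RCD(K,N)$-spaces, Gigli's splitting theorem \cite{Gi}
led to rectifiability \cite{MN} and to the constancy of dimension \cite{BS}.
Outside this class, rectifiability is a basic open problem.
The closest result known to us is that of Magnabosco, Mondino and Rossi \cite{MMR}.
It treats $\CD(K,N)$-spaces of Hausdorff dimension less than five,
and it assumes pointwise Ahlfors regularity and uniqueness of tangents.

Finsler manifolds $(M,F,\fm)$ with weighted Ricci curvature $\Ric_N\ge K$ are the main source of
non-Riemannian $\CD(K,N)$-spaces \cite{Oint}.
Much of the analysis on Riemannian manifolds carries over to them.
Building on the Bochner formula of \cite{OSbw}, Ohta \cite{Osemi} obtained the $L^1$-gradient estimate
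and Bakry--Ledoux's isoperimetric inequality, working with finite uniform smoothness and convexity constants
$\sS_F$ and $\sC_F$.
He also pointed out what is missing: the heat flow does not contract the Wasserstein distance \cite{OSnc}.
In the same way, beyond Berwald spaces a straight line is known to give only a measure-preserving
diffeomorphic splitting \cite{Osplit}, and this does not control distances in a limit.

We show that the conclusions of the Riemannian theory hold nevertheless.
Let $\sA_F$ be the supremum of the Cartan tensor (see \S\ref{ssc:F}).
Denote by $\cM(K,N,\Lambda)$ the class of complete Finsler manifolds of dimension at most $N<\infty$ with
\[ \Ric_N\ge K,\qquad \max\{\sS_F,\sC_F,\sA_F\}\le\Lambda . \]
Convergence is understood with respect to the length distance $\hd$ of $\max\{F(v),F(-v)\}$.
This is the usual distance when $F$ is reversible.

\begin{thm}[Structure of Finsler Ricci limit spaces]
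Let $(X,\hd,\fm)$ be a pointed measured Gromov--Hausdorff limit of a sequence in $\cM(K,N,\Lambda)$.
Then there is an integer $k\in[0,N]$ with the following properties.
\begin{enumerate}[{\rm (i)}]
\item Up to an $\fm$-null set, $X$ is a countable union of Borel sets that are bi-Lipschitz to subsets of $\R^k$,
and on which $\fm$ is absolutely continuous with respect to the $k$-dimensional Hausdorff measure.
\item At $\fm$-almost every point the tangent cone of $X$ is unique.
It is a $k$-dimensional normed space with a multiple of the Lebesgue measure.
\end{enumerate}
\end{thm}

The bound $\Lambda$ concerns each tangent norm separately and is invariant under scaling.
It holds for some $\Lambda$ on every compact Finsler manifold, and uniformly for
Randers metrics $\alpha+\beta$ with $\|\beta\|_\alpha\le b<1$.
Apart from $\Ric_N\ge K$, nothing is assumed about how the norm varies from point to point.
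Collapsing is allowed.
We do not settle the problem for all $\CD(K,N)$-spaces:
the proof uses the smooth approximating manifolds and the bound $\Lambda$.

Applying the theorem to asymptotic cones, we recover a classical consequence of \cite{CG}.
See \cite{Osplit} for topological consequences of splitting in the Berwald case,
and \cite{MR} for related results on the failure of $\CD(K,N)$ in sub-Finsler geometry.

\begin{cor}
If a compact Finsler manifold satisfies $\Ric_N\ge0$ for some finite $N\ge\dim M$,
then its fundamental group has an abelian subgroup of finite index.
\end{cor}

The proof of the theorem has three steps.
First we show that contraction along geodesics towards a point $p$ is uniformly Lipschitz outside a small set
(Theorem~\ref{th:Lip}).
Riemannian estimates of this kind \cite{CN,BS} integrate a Hessian along short geodesics.
This is not available here, since a Finsler Hessian is adapted to one direction only.
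Instead we bound the volume of the region swept out by almost minimal curves, and show that this region is connected.
The volume bounds use an excess estimate in the spirit of \cite{AG,CN}
and the contact set method of Cabr\'e \cite{Ca}.

Second, we use the contraction to slide pieces of a minimal geodesic and compare lengths.
The result is a reverse H\"older inequality with constant close to $1$,
which we iterate in the manner of Gehring \cite{Ge}.
It follows that a minimal geodesic that does not move essentially straight away from $p$
is very rarely almost tangent to the gradient of $d(p,\cdot)$ (Proposition~\ref{pr:key}).

Third, Cheeger's differentiation theorem \cite{Ch} says that the limit is infinitesimally finite-dimensional.
Hence a typical short geodesic is often almost tangent to one of a few such gradients.
So finitely many distance functions separate nearby points at a linear rate, and rectifiability follows.

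Section~\ref{sc:prel} collects the background.
Section~\ref{sc:stab} contains the volume and Lipschitz estimates.
The theorem and the corollary are proved in Section~\ref{sc:rect}.

\section{Geometry and analysis on Finsler manifolds}\label{sc:prel}

We follow the conventions of \cite[\S2]{Osemi}; see also \cite{BCS,Obook}.
Manifolds are connected, without boundary and of dimension at least two, and $\fm$ is a positive smooth measure.
Multiplying $F$ by a constant, we assume from now on that $K=-1$.
Thus $(M,F,\fm)\in\cM(-1,N,\Lambda)$.
Unless further dependence is indicated, $C$ denotes constants depending only on $N$ and $\Lambda$.

\subsection{Uniformity constants}\label{ssc:F}

For $v\ne0$ let $g_v$ be the Hessian of $F^2/2$ at $v$, and put $|w|_v^2:=g_v(w,w)$.
The Cartan tensor is $A_v:=\frac14F(v)D^3(F^2)(v)$. We set
\[ \sS_F:=\sup\frac{|w|_v^2}{F^2(w)},\qquad \sC_F:=\sup\frac{F^2(w)}{|w|_v^2},\qquad
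\sA_F:=\sup\frac{|A_v(w,w,w)|}{|w|_v^3}, \]
where $v,w$ are nonzero vectors at a common point.
We have $F(-v)\le\Lambda F(v)$, so the asymmetric distance $d$ of $F$ satisfies $d\le\hd\le\Lambda d$.
Balls $B(x,r)$ and Lipschitz constants always refer to $\hd$.
The reverse structure $v\mapsto F(-v)$ belongs to the same class.

The bound on $\sA_F$ will be used only through the next lemma.

\begin{lemma}\label{lm:Taylor}
Let $F(V)=1$ and $g_V(V,w)=0$.
\begin{enumerate}[{\rm (i)}]
\item If $F((1-e)V+w)=1$, then $0\le e\le C$ and $|w|_V^2\le 2e+Ce^{3/2}$.
\item For $\mu>0$ we have
$\displaystyle F(\mu V+w)\le\mu+\frac{|w|_V^2}{2\mu}\Big(1+C\frac{|w|_V}{\mu}\Big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For every tangent vector $\xi$ we have
\begin{equation}\label{eq:Taylor}
\big|F^2(V+\xi)-|V+\xi|_V^2\big|\le C|\xi|_V^3 .
\end{equation}
This is Taylor's formula if $|\xi|_V\le1/2$, and it is trivial otherwise.
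Taking $\xi=w/\mu$ gives (ii).
Since $g_v\ge\Lambda^{-2}g_V$ for all $v\neq0$, we also have
$F^2(V+\xi)\ge1+2g_V(V,\xi)+\Lambda^{-2}|\xi|_V^2$.
For $\xi=-eV+w$ this reads $e^2+|w|_V^2\le2\Lambda^2e$.
Then \eqref{eq:Taylor} gives $(1-e)^2+|w|_V^2\le1+Ce^{3/2}$, which proves (i).
\end{proof}

\subsection{Weighted Ricci curvature and Jacobians}

Let $\gamma$ be a nonconstant geodesic.
Let $Y(t)$ be an invertible matrix of Jacobi fields in a parallel $g_{\dot\gamma}$-orthonormal frame,
such that $\cH:=Y'Y^{-1}$ is symmetric.
This is the case for the variations $\exp_p(tv)$ and $\exp_x(t\Grad\phi(x))$.
The corresponding Jacobian $J(t)$ with respect to $\fm$ satisfies
\begin{equation}\label{eq:Ric}
(\log J)''=-\|\cH\|_{\mathrm{HS}}^2-\Ric_\infty(\dot\gamma)
\le-\frac{\{(\log J)'\}^2}{N}-\Ric_N(\dot\gamma),
\end{equation}
and $\Ric_\infty\ge\Ric_N\ge-F^2$ (see \cite{Oint,OSbw,Obook}).
If $J>0$ on $(0,T)$, $T\le2$, and $\gamma$ has speed at most $R$, then Riccati comparison gives
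\begin{equation}\label{eq:J}
-\frac{C(R)}{T-t}\le(\log J)'(t)\le\frac{C(R)}{t}.
\end{equation}

Given $p\in M$ and $t\in(0,1]$, the \emph{homothety} $T_t(x):=\exp_p(t\exp_p^{-1}x)$
is defined and injective outside the cut locus of $p$, which is a null set.
By \eqref{eq:J},
\begin{equation}\label{eq:MCP}
\fm\big(T_t(Z)\big)\ge t^{C(R)}\,\fm(Z)\qquad\text{for Borel sets }Z\subset\{d(p,\cdot)\le R\}.
\end{equation}
In particular $\fm$ is uniformly locally doubling.
Applying \eqref{eq:MCP} to $F$ and to its reverse, and integrating along geodesics,
gives a uniform local $(1,1)$-Poincar\'e inequality as in \cite{CC1}; see also \cite{Xi}.
We will also use the Bishop--Gromov inequality with exponent $N$ \cite{Oint}.

\subsection{Nonlinear Laplacian and weak Harnack inequality}

The gradient $\Grad\phi$ is the Legendre transform of $d\phi$.
The Laplacian $\Lap\phi:=\Div_\fm\Grad\phi$ is understood in the weak sense.
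Solutions of $\Lap\phi=\mathrm{const}$ are $C^1$, and they are smooth where $d\phi\ne0$ \cite{GS,OShf}.
For $\theta>0$ put
\[ c_\theta(x,y):=\frac{d(x,y)^2}{2\theta},\qquad\text{so that}\qquad
c_{\theta+\theta'}(x,z)\le c_\theta(x,y)+c_{\theta'}(y,z). \]
The Laplacian comparison theorem \cite{OShf}, for $F$ and for its reverse, gives
\begin{equation}\label{eq:Lap}
\Lap\big[c_\theta(x,\cdot)\big]\le\frac{C(R)}{\theta},\qquad
\Lap\big[-c_\theta(\cdot,x)\big]\ge-\frac{C(R)}{\theta}\qquad\text{on }B(x,R).
\end{equation}

\begin{lemma}\label{lm:Har}
Let $r\le1$ and $a\ge0$. Let $\phi,\psi$ be continuous $H^1$-functions on $B(z,4r)$ with $f:=\phi-\psi\ge0$.
\begin{enumerate}[{\rm (i)}]
\item If $\Lap\phi-\Lap\psi\le a$, then $f\le C(\inf_{B(z,r)}f+ar^2)$
on a subset of $B(z,r)$ of measure at least $\frac23\fm(B(z,r))$.
\item If $\Lap\phi-\Lap\psi\le-a$, then $f(z)\ge ar^2/C$.
\end{enumerate}
\end{lemma}

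\begin{proof}
We have $\Grad\phi-\Grad\psi=\cA\,df$, where $\cA$ is the average of the Hessian of $(F^*)^2/2$
over the segment from $d\psi$ to $d\phi$.
The symmetric tensor $\cA$ is measurable and satisfies
$\Lambda^{-1}F^*(\xi)^2\le\cA(\xi,\xi)\le\Lambda F^*(\xi)^2$ \cite[\S2.2]{Osemi}.
Moser's weak Harnack inequality for $\Div_\fm(\cA\,df)\le a$ depends only on this bound
and on the doubling and Poincar\'e constants (see \cite{SC,St1};
the constant term is treated as in \cite[Theorem~8.18]{GT}).
For some $\alpha=\alpha(N,\Lambda)>0$ it reads
\[ \bigg(\frac1{\fm(B(z,r))}\int_{B(z,r)}f^\alpha\,d\fm\bigg)^{1/\alpha}
\le C\Big(\inf_{B(z,r)}f+ar^2\Big). \]
Chebyshev's inequality gives (i).

For (ii), take a cut-off function $\chi$ for $B(z,r)\subset B(z,2r)$ and test with $\chi^2/(f+\ve)$. This gives
\[ a\int\frac{\chi^2}{f+\ve}\,d\fm\le\int\cA(d\chi,d\chi)\,d\fm\le\frac{C}{r^2}\,\fm\big(B(z,r)\big). \]
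Hence $f\ge ar^2/C$ on half of $B(z,r)$. Now apply (i) with $a=0$.
\end{proof}

\subsection{Limit spaces}\label{ssc:lim}

Let $(M_i,\hd_i,\fm_i,o_i)\to(X,\hd,\fm,o)$, with the normalization $\fm_i(B(o_i,1))=1$.
By the doubling property, every sequence in our class has such a convergent subsequence.
We realize the convergence in one proper metric space, in which $\fm_i\to\fm$ weakly.
The function $d_i$ is $1$-Lipschitz in each variable.
So we may also assume that $d_i$ converges locally uniformly to a function $d$ on $X\times X$,
and then $d\le\hd\le\Lambda d$.
We exclude the trivial case where $X$ is a point; then $\fm$ has no atoms.

The doubling property and the Poincar\'e inequality pass to $X$ \cite{Ch,Ke}. Write
\[ \Lip f(x):=\limsup_{y\to x}\frac{|f(y)-f(x)|}{\hd(x,y)} . \]
By Cheeger's theorem \cite{Ch}, almost all of $X$ is covered by countably many \emph{charts} $(U,\varphi)$.
Here $U$ is a Borel set and $\varphi:X\to\R^k$ is Lipschitz, with $k$ depending on the chart.
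For every Lipschitz function $f$ and almost every $x\in U$, there is a unique $Df(x)\in\R^k$ with
\begin{equation}\label{eq:diff}
\Lip\big(f-Df(x)\cdot\varphi\big)(x)=0 .
\end{equation}
Moreover, $\varphi_\#(\fm|_U)$ is absolutely continuous with respect to the Lebesgue measure \cite{DMR}.
In general $\varphi$ is far from injective, as the Heisenberg group shows.
Our task is to rule this out.

\section{Stability of minimal geodesics}\label{sc:stab}

\subsection{A contact set estimate}

The first lemma bounds the measure of the set of points $y$ for which a given point $z$
is an almost minimizer in the Hopf--Lax formula.

\begin{lemma}\label{lm:well}
Let $a,\theta>0$ satisfy $\theta a\le L$, and let $r\le1$ satisfy $B(z,5r)\ne M$.
Let $\phi$ be locally Lipschitz with $\Lap\phi\le a$ on $B(z,5r)$.
Denote by $W$ the set of $y\in B(z,L)$ such that
\[ \phi(z)+c_\theta(z,y)\le\phi(x)+c_\theta(x,y)+ar^2\qquad\text{for all }x\in M. \]
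Then $\fm(W)\le C(L)\,\fm(B(z,r))$.
\end{lemma}

\begin{proof}
Choose a smooth open set $\Omega$ with $B(z,4r)\subset\Omega\subset B(z,5r)$.
For a constant $C_1>1$, solve $\Lap\tilde\phi=C_1a$ in $\Omega$ with $\tilde\phi=\phi$ on $\partial\Omega$,
by minimizing the associated strictly convex functional.
The solution is continuous on $\overline\Omega$, and $\tilde\phi\le\phi$ by comparison.
By Lemma~\ref{lm:Har}(ii), we can fix $C_1=C_1(N,\Lambda)$ so that $\tilde\phi(z)<\phi(z)-ar^2$.

Let $y\in W$. The function $\tilde\phi+c_\theta(\cdot,y)$ is smaller at $z$ than anywhere on $\partial\Omega$.
So its minimum over $\overline\Omega$ is attained at some $x\in\Omega$.
The first variation formula gives $y=\exp_x(\theta\Grad\tilde\phi(x))$.
If $d\tilde\phi(x)=0$, then $y=x\in\Omega$.

Otherwise $\tilde\phi$ is smooth near $x$.
The geodesic $\gamma(t)=\exp_x(t\Grad\tilde\phi(x))$, $t\in[0,\theta]$, locally minimizes
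$\tilde\phi(\gamma(0))+\frac12\int F^2(\dot\gamma)\,dt$ among curves ending at $y$.
By the second variation formula, the Jacobian $J(t)$ of $\exp(t\Grad\tilde\phi)$ at $x$ is positive for $t<\theta$.
We have $J(0)=1$ and $(\log J)'(0)=\Lap\tilde\phi(x)$, so \eqref{eq:Ric} gives
\[ J(\theta)\le\exp\Big(\theta C_1a+\frac{d(x,y)^2}2\Big)\le C(L). \]
The area formula yields $\fm(W)\le C(L)\,\fm(\Omega)$, and the doubling property finishes the proof.
\end{proof}

\subsection{Almost minimal curves}

Let $\gamma:[0,t_+]\to M$ be a nonconstant minimal geodesic starting at $p$.
Let $0<s<t<t_+\le2$ and $y:=\gamma(t)$. The \emph{defect}
\begin{equation}\label{eq:D}
D(z):=c_s(p,z)+c_{t-s}(z,y)-c_t(p,y)\ \ge0
\end{equation}
is the extra action needed to travel from $p$ to $y$ through $z$ at time $s$.
It vanishes only at $\gamma(s)$, because $\gamma$ remains minimal beyond $y$.

\begin{proposition}\label{pr:sec}
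Suppose that the length $\ell$ of $\gamma$ is at most $R$, and that $\tau>0$ satisfies
$\tau\le\min\{s,t-s,t_+-t\}$ and $t-s\le R\tau$.
Let $r\le\tau$ with $10r<\ell$, and put $S:=\{D<r^2/\tau\}$. Then:
\begin{enumerate}[{\rm (i)}]
\item $\fm(B(y,r))\le C(R)\,\fm(B(z,r))$ for all $z\in S$, in particular for $z=\gamma(s)$;
\item $S$ is covered by at most $C(R)$ balls of radius $2r$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\phi:=c_s(p,\cdot)$ and $\psi:=c_{t_+}(p,\gamma(t_+))-c_{t_+-t}(\cdot,\gamma(t_+))$, and define
\[ H(z,y'):=\phi(z)+c_{t-s}(z,y')-\psi(y'). \]
Then $H\ge0$ and $H(\cdot,y)=D$.
All points considered below lie within distance $C(R)$ of $p$, and no ball of radius $5r$ equals $M$.
By \eqref{eq:Lap}, Lemma~\ref{lm:Har}(i) applies to $H$ in each variable with $a=C(R)/\tau$.
Hence there is $L=C(R)$ such that, for every $z\in S$,
\begin{equation}\label{eq:most}
\begin{split}
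H(\cdot,y)&\le Lr^2/\tau\quad\text{on two thirds of }B(z,r),\\
H(z,\cdot)&\le Lr^2/\tau\quad\text{on two thirds of }B(y,r).
\end{split}
\end{equation}
We take $L$ so large that also $\Lap\phi\le L/\tau$ and $\Lap\psi\ge-L/\tau$ in the region considered.

If $H(z,y')\le Lr^2/\tau$, then $H(z,y')\le H(x,y')+Lr^2/\tau$ for all $x$, since $H\ge0$.
This is the condition in Lemma~\ref{lm:well}, with $a=L/\tau$ and $\theta=t-s$.
Together with the second line of \eqref{eq:most}, that lemma proves (i).

In the same way, Lemma~\ref{lm:well} for the reverse structure and the function $-\psi$ gives
\[ \fm\big(\{H(\cdot,y)\le Lr^2/\tau\}\big)\le C(R)\,\fm\big(B(y,r)\big). \]
Let $z_1,\dots,z_m\in S$ be $2r$-separated.
By the first line of \eqref{eq:most} and by (i),
the left-hand side is at least $m\,\fm(B(y,r))/C(R)$.
Hence $m\le C(R)$, which proves (ii).
\end{proof}

\subsection{Lipschitz estimate for homotheties}

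If the set $S$ above is connected, then (ii) bounds its diameter.
We now show that this is the case for most geodesics, at all scales simultaneously.
Fix $p\in M$ and write
\[ u:=d(p,\cdot),\qquad V:=\Grad u,\qquad \cR:=\{1\le u\le2\}. \]

\begin{theorem}[Lipschitz estimate]\label{th:Lip}
For every $\tau\in(0,1/20]$ there is a Borel set $G\subset\cR$, disjoint from the cut locus of $p$,
such that the following hold for all $s\in[1-\tau,1]$.
\begin{enumerate}[{\rm (i)}]
\item $\fm(\cR\setminus G)\le C\tau\,\fm(\{u\le3\})$.
\item $T_s|_G$ is $C$-Lipschitz.
\item $|dT_s(w)|_V\le\exp\big(C\sqrt{(1-s)/\tau}\big)\,|w|_V$ for all $x\in G$ and $w\in T_xM$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: the set $G$.}
Let $\cD:=\{u\le3\}\setminus T_{1/(1+4\tau)}(\{u\le3\})$. By \eqref{eq:MCP},
\[ \fm(\cD)\le C\tau\,\fm(\{u\le3\}). \]
For $x\in\cR\setminus\cD$ there is a minimal geodesic $\gamma_x:[0,1+2\tau]\to M$
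with $\gamma_x(0)=p$ and $\gamma_x(1)=x$. Put $y_x:=\gamma_x(1+\tau)$.

Let $\cV$ be the set of $v\in T_pM$ with $F(v)\le3$ for which the geodesic $\exp_p(tv)$
\begin{itemize}
\item is minimal on $[0,1-\tau]$ but not on $[0,1+\tau]$, and
\item has no conjugate point in $(0,1+\tau)$.
\end{itemize}
Since $(1-2\tau)(1+4\tau)\ge1+\tau$, the map $v\mapsto\exp_p((1-2\tau)v)$ sends $\cV$ injectively into $\cD$.
The upper bound in \eqref{eq:J} and the area formula show that
$Z:=\exp_p((1+\tau)\cV)$ satisfies $\fm(Z)\le C\fm(\cD)$. Define
\[ G:=\{x\in\cR\setminus\cD \mid y_x\notin Z\}. \]
The map $x\mapsto y_x$ is injective.
Its Jacobian is at least $1/C$, by the lower bound in \eqref{eq:J} with $T=1+2\tau$.
This proves (i).

\emph{Step 2: quadratic growth of the defect.}
For $x\in G$ and $s\in[1-\tau,1]$, let $D_{x,s}$ be the defect \eqref{eq:D} of $\gamma_x$ with $t=1+\tau$.
We claim that
\begin{equation}\label{eq:growth}
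\{D_{x,s}<r^2/\tau\}\subset B\big(T_s(x),Cr\big)\qquad\text{for all }r\in(0,\tau].
\end{equation}
Suppose that $D_{x,s}$ has a local minimum at a point $z$ with $0<D_{x,s}(z)<\tau$.
Concatenate minimal geodesics from $p$ to $z$ and from $z$ to $y_x$,
parametrized by $[0,s]$ and $[s,1+\tau]$.
This curve minimizes the action among uniformly nearby curves with the same endpoints.
So it is a geodesic $\exp_p(tv)$ without conjugate points in $(0,1+\tau)$.
It is minimal on $[0,s]$. It is not minimal on $[0,1+\tau]$, since $D_{x,s}(z)>0$.
Finally $F(v)\le3$, since $D_{x,s}(z)<\tau$.
Thus $v\in\cV$ and $y_x\in Z$, contrary to $x\in G$.

Each component of the bounded open set $\{D_{x,s}<r^2/\tau\}$ contains a local minimum of $D_{x,s}$.
By what we have just shown, that minimum is the unique zero $T_s(x)$.
So the set is connected, and Proposition~\ref{pr:sec}(ii) gives \eqref{eq:growth}.

\emph{Step 3: proof of {\rm (ii)}.}
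Let $x,x'\in G$ and $r:=\hd(x,x')>0$.
Since $T_s$ moves points of $\cR$ by at most $C\tau$, we may assume that $r/\tau$ is
smaller than a constant of our choice.
Both $D_{x,1}$ and $D_{x',1}$ vanish somewhere in $B(x,2r)$.
By \eqref{eq:Lap} and Lemma~\ref{lm:Har}(i), there is a point $z$ at which both are less than $Cr^2/\tau$.
Let $z_s$ be the point at time $s$ of a minimal geodesic $[0,1]\to M$ from $p$ to $z$.
The triangle inequality for $c_\theta$ gives
\[ D_{x,s}(z_s)\le D_{x,1}(z),\qquad D_{x',s}(z_s)\le D_{x',1}(z). \]
By \eqref{eq:growth}, both $T_s(x)$ and $T_s(x')$ lie within $Cr$ of $z_s$.

\emph{Step 4: proof of {\rm (iii)}.}
Integrate the identity in \eqref{eq:Ric} along $\gamma_x$ and use \eqref{eq:J} with $T=1+2\tau$. We obtain
\[ \int_{1-\tau}^1\|\cH\|_{\mathrm{HS}}^2\,dt\le(\log J)'(1-\tau)-(\log J)'(1)+C\tau\le\frac C\tau . \]
The Jacobi field $w(t):=dT_t(w)$ satisfies $w'=\cH w$.
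So $|(\log|w(t)|_V)'|\le\|\cH\|_{\mathrm{HS}}$, and (iii) follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Cheeger--Colding's rectifiability theorem}\label{sc:rect}

\subsection{Key estimate}

We keep the notation of Theorem~\ref{th:Lip}.
Let $\sigma:[0,L]\to\cR$ be a minimal geodesic of unit speed.
We write $u(t):=u(\sigma(t))$ and set
\[ e(t):=1-u'(t)\ge0,\qquad \beta:=\big|\{t\in[0,L]\mid\sigma(t)\notin G\}\big|, \]
where $|\cdot|$ is the Lebesgue measure.
By Lemma~\ref{lm:Taylor}, $\sqrt{2e}$ plays the role of the angle between $\dot\sigma$ and $V$.
For $\delta>0$ define the set of times of almost tangency
\[ U_\delta:=\bigg\{t\in(0,L]\ \bigg|\ \int_{t'}^te<\delta^2(t-t')\ \text{ for some }t'\in[0,t)\bigg\}. \]

\begin{proposition}[Geodesics do not turn]\label{pr:key}
There is $C_0=C_0(N,\Lambda)\ge4$ with the following property.
Let $0<\delta_0\le1/C_0$ and $\delta_j:=2^{-j}\delta_0$. Suppose that $L\le\tau\delta_0^2$, and let $t_1\in(0,L)$.
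Then at least one of the following holds:
\begin{enumerate}[{\rm (A)}]
\item $u(L)-u(a)\ge(1-\delta_0^2)(L-a)$ for some $a\in[0,t_1)$;
\item $|U_{\delta_j}\cap(0,t_1)|\le(C_0\delta_0)^jL+C_0\beta\delta_j^{-3}$ for all $j\ge0$.
\end{enumerate}
\end{proposition}

The point is that the exponent of decay in (B) can be made arbitrarily large by choosing $\delta_0$ small.

\begin{proof}
\emph{Step 1: sliding.}
Let $0<\delta\le\delta_0\le1/4$, and let $I=[a,b]\subset[0,L]$ satisfy
\begin{equation}\label{eq:sun}
\int_a^te\le\delta^2(t-a)\quad\text{for all }t\in I,\qquad\int_a^be=\delta^2|I| .
\end{equation}
Let $\beta_I$ be the measure of $\{t\in I\mid\sigma(t)\notin G\}$. We claim that
\begin{equation}\label{eq:RH}
\int_I(\sqrt e-\delta)^2\le C\delta_0\delta^2|I|+\frac{C\beta_I}{\delta}.
\end{equation}
This is clear if $\beta_I=|I|$, so assume $\beta_I<|I|$.
We build a competitor for $\sigma|_I$ that performs the same transversal motion at a constant angle. Put
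\[ \mu(t):=\frac{1-\delta^2}{\delta}\sqrt{e(t)},\qquad \tilde u(t):=u(a)+\int_a^t\mu . \]
By the Cauchy--Schwarz inequality and \eqref{eq:sun},
\[ 0\le\tilde u(t)-u(a)\le(1-\delta^2)(t-a)\le u(t)-u(a)\le t-a . \]
Hence $s(t):=\tilde u(t)/u(t)$ lies in $[1-\tau\delta_0^2,1]$. The function $s$ is $C/\delta$-Lipschitz.

Let $\cT\subset I$ be a nonempty compact set with $\sigma(\cT)\subset G$, and put $\beta':=|I\setminus\cT|$.
For $t\in\cT$ define
\[ \tilde\sigma(t):=T_{s(t)}\big(\sigma(t)\big). \]
By Theorem~\ref{th:Lip}(ii), $\tilde\sigma$ is $C/\delta$-Lipschitz on $\cT$.
Extend it to $[t_-,t_+]:=[\min\cT,\max\cT]$ by minimal geodesics over the gaps.
The added pieces have total length at most $C\beta'/\delta$.

At almost every $t\in\cT$, write $\dot\sigma=(1-e)V+w$ with $g_V(V,w)=0$.
The homothety preserves the rays from $p$, and $u\circ T_s=su$. Therefore
\[ \dot{\tilde\sigma}=\mu V+\tilde w,\qquad\tilde w:=dT_{s(t)}(w),\qquad g_V(V,\tilde w)=0 . \]
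Theorem~\ref{th:Lip}(iii) gives $|\tilde w|_V\le(1+C\delta_0)|w|_V$.
Lemma~\ref{lm:Taylor}(i) gives $|w|_V^2\le2e+Ce^{3/2}\le Ce$, so $|\tilde w|_V\le C\delta\mu$.
Now Lemma~\ref{lm:Taylor}(ii) yields
\begin{equation}\label{eq:speed}
F(\dot{\tilde\sigma})\le\mu+(1+C\delta_0)\,\delta\sqrt e+C\delta e .
\end{equation}
(Where $e=0$, both sides vanish.)

It remains to connect the endpoints. Moving along $\sigma$ and along rays from $p$, we find
\begin{align*}
d\big(\sigma(a),\tilde\sigma(t_-)\big)&\le(1+\Lambda)(t_--a)\le C\beta',\\
d\big(\tilde\sigma(t_+),\sigma(b)\big)&\le u(t_+)-\tilde u(t_+)+(b-t_+)\le u(b)-\tilde u(t_+)+C\beta' .
\end{align*}
Also $\int_\cT\mu\le\tilde u(t_+)-u(a)$.
Since $\sigma$ is minimal, these bounds and \eqref{eq:speed} give
\[ |I|\le u(b)-u(a)+(1+C\delta_0)\,\delta\int_I\sqrt e+C\delta\int_Ie+\frac{C\beta'}\delta . \]
We have $|I|-u(b)+u(a)=\int_Ie=\delta^2|I|$ and $\int_I\sqrt e\le\delta|I|$.
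Choosing $\cT$ so that $\beta'\to\beta_I$, we obtain
\[ \delta^2|I|-\delta\int_I\sqrt e\le C\delta_0\delta^2|I|+\frac{C\beta_I}\delta . \]
The left-hand side is one half of the integral in \eqref{eq:RH}. This proves the claim.

\emph{Step 2: iteration.}
We use Riesz's rising sun construction.
Put $E_\delta(t):=\int_0^te-\delta^2t$.
Then $U_\delta$ is the set where $E_\delta(t)<\max_{[0,t]}E_\delta$.
It is relatively open, it increases with $\delta$, and it does not contain $0$.
The running maximum of $E_\delta$ is constant on each component of $U_\delta$.

If $[t_1,L]\subset U_{\delta_0}$, let $a<t_1$ be the last point outside $U_{\delta_0}$.
Then $E_{\delta_0}(L)<E_{\delta_0}(a)$, which is (A).

Otherwise choose $b_*\in[t_1,L]\setminus U_{\delta_0}$, and put $O_j:=U_{\delta_j}\cap(0,b_*)$.
The endpoints of a component of $O_j$ lie outside $U_{\delta_j}$.
So its closure satisfies \eqref{eq:sun} with $\delta=\delta_j$.
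In particular, the mean of $\sqrt e$ over a component of $O_{j+1}\subset O_j$ is at most $\delta_j/2$.
By Jensen's inequality and \eqref{eq:RH},
\[ \frac{\delta_j^2}4|O_{j+1}|\le\int_{O_j}(\sqrt e-\delta_j)^2
\le C\delta_0\delta_j^2|O_j|+\frac{C\beta}{\delta_j}. \]
Thus $|O_{j+1}|\le C_0\delta_0|O_j|+C_0\beta\delta_j^{-3}$ for a suitable $C_0$.
When $C_0\delta_0\le1$, (B) follows by induction.
\end{proof}

\subsection{Separation by distance functions}

Let $X$ be a limit space as in \S\ref{ssc:lim}, and write $d_p:=d(p,\cdot)$ for $p\in X$.

\begin{proposition}\label{pr:sep}
For almost every $x_0\in X$ there is a finite set $P\subset X$ such that
\[ \max_{p\in P}\big\{d_p(x_0)-d_p(x)\big\}\ge\frac12\,d(x,x_0) \]
for all $x$ sufficiently close to $x_0$.
The sets $P$ can be taken from one countable subset of $X$.
\end{proposition}

\begin{proof}
It suffices to treat points of $U\cap B_0$, where $(U,\varphi)$ is a chart of dimension $k$
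and $B_0$ is an open ball of radius $1/2$.
Let $Q$ be a countable dense subset of $B_0$.
For each $q\in Q$ choose points $q_i\in M_i$ converging to $q$.

\emph{Step 1: the constants.}
Put $\kappa:=1/(100\Lambda)$ and $\delta_0:=4^{-k-1}/C_0$. For $j\ge0$ let
\[ \eta:=\frac{\delta_j^2}{8\Lambda},\qquad J:=\Big(1+\frac2\eta\Big)^k . \]
As $j\to\infty$ we have $J=O(4^{jk})$, while $(C_0\delta_0)^j=4^{-j(k+1)}$. So we can fix $j$ with
\begin{equation}\label{eq:j}
(C_0\delta_0)^j\le\frac{\kappa}{4J}.
\end{equation}
Let $\ve>0$ be small; it will depend only on $N$, $\Lambda$ and $k$.

\emph{Step 2: the point $x_0$.}
For a finite set $P\subset Q$ with $\#P\le J$, let $E_P$ be the Borel set of points $z$ such that
\[ \min_{p\in P}\Lip(d_q-d_p)(z)\le\eta\qquad\text{for all }q\in Q. \]
These countably many sets cover almost all of $U$.
Indeed, suppose that \eqref{eq:diff} holds at $z$ for all the functions $d_q$.
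The vectors $Dd_q(z)$ lie in the unit ball of the norm $\xi\mapsto\Lip(\xi\cdot\varphi)(z)$ on $\R^k$.
A maximal $\eta$-separated subset of them has at most $J$ elements, and it provides $P$.

Next let $p\in Q$, let $\rho\in(0,1]$ be rational, and let $\tau\le1/20$ be a power of $2$.
The rescaled manifold $(M_i,F_i/\rho,\fm_i)$ belongs to $\cM(-1,N,\Lambda)$.
Apply Theorem~\ref{th:Lip} to it with center $p_i$, and call the resulting set $G_i(p,\rho,\tau)$.
Pass to a diagonal subsequence so that, for all $(p,\rho,\tau)$, the restriction of $\fm_i$ to
\[ \{\rho\le d_i(p_i,\cdot)\le2\rho\}\setminus G_i(p,\rho,\tau) \]
converges weakly.
The limit is at most $\fm$, so it has a density $f_{p,\rho,\tau}$.
Theorem~\ref{th:Lip}(i) gives $\sum_\tau\int f_{p,\rho,\tau}\,d\fm<\infty$.
Hence $f_{p,\rho,\tau}\to0$ almost everywhere as $\tau\to0$.

Almost every $x_0\in(U\cap B_0)\setminus Q$ is a density point of some $E_P$,
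is a Lebesgue point of every $f_{p,\rho,\tau}$, and satisfies $\lim_{\tau\to0}f_{p,\rho,\tau}(x_0)=0$
for all $p$ and $\rho$. Fix such $x_0$ and $P$.
For $p\in P$ choose $\rho_p$ with $\rho_p<d_p(x_0)<2\rho_p$. Then choose $\tau$ with
\[ \sum_{p\in P}f_{p,\rho_p,\tau}(x_0)<\ve . \]
Write $G_{p,i}:=G_i(p,\rho_p,\tau)$.

\emph{Step 3: a good geodesic.}
Let $x\ne x_0$, and put $\ell:=d(x,x_0)$ and $B:=\overline B(x_0,3\Lambda\ell)$.
If $\ell$ is small enough, then $B\subset B_0$. Moreover, for all $p\in P$ we have
$\rho_p<d_p<2\rho_p$ on $B$ and $2\ell\le\rho_p\tau\delta_0^2$, and
\[ \fm(B\setminus E_P)+\sum_{p\in P}\int_Bf_{p,\rho_p,\tau}\,d\fm\le2\ve\,\fm(B). \]
Choose $q\in Q$ with $\hd(q,x)<\kappa\ell$.
For $h>0$, let $E^h$ be the closed set of points $z\in X$ for which some $p\in P$ satisfies
\[ |(d_q-d_p)(z')-(d_q-d_p)(z)|\le3\Lambda\eta h\qquad\text{for all }z'\in B(z,2\Lambda h). \]
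Every point of $E_P$ lies in $E^h$ for all small $h$. So we can fix $h<\kappa\ell/10$ with
\[ \fm(B\setminus E^h)\le\fm(B\setminus E_P)+\ve\,\fm(B). \]

Let $E_i$ be the set of points of $M_i$ at distance less than $\eta h$ from $E^h$.
Choose $x_{0,i}\in M_i$ converging to $x_0$, and put
\[ Z_i:=\overline B(x_{0,i},2\Lambda\ell)\setminus\Big(E_i\cap\bigcap_{p\in P}G_{p,i}\Big). \]
Weak convergence gives $\limsup_i\fm_i(Z_i)\le3\ve\,\fm(B)$.
By the doubling property, $\fm_i(Z_i)\le C\ve\,\fm_i(B(x_{0,i},\kappa\ell))$ for large $i$.

Consider the minimal geodesics $[0,1]\to M_i$ from $q_i$ to the points $y\in B(x_{0,i},\kappa\ell)$.
For large $i$ they have length between $0.9\ell$ and $1.1\ell$, and they stay in $B(x_{0,i},2\Lambda\ell)$.
By \eqref{eq:MCP}, for each $t\in[\kappa,1]$, the proportion of points $y$
whose geodesic is in $Z_i$ at time $t$ is at most $C\ve$.
By Fubini's theorem we can choose $y$ so that the part of its geodesic over $[\kappa,1]$,
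parametrized by arclength as $\sigma:[0,L]\to M_i$, satisfies
\begin{equation}\label{eq:bad}
\big|\{t\in[0,L]\mid\sigma(t)\in Z_i\}\big|\le C\ve L .
\end{equation}

\emph{Step 4: conclusion.}
Let $t\in[h,\kappa L)$ with $\sigma(t)\notin Z_i$.
Then $\sigma(t)\in E_i$ and $\hd_i(\sigma(t-h),\sigma(t))\le\Lambda h$.
So, for large $i$, there is $p\in P$ such that $d_i(q_i,\cdot)-d_i(p_i,\cdot)$
changes by at most $6\Lambda\eta h<\delta_j^2h$ between $\sigma(t-h)$ and $\sigma(t)$.
The function $d_i(q_i,\cdot)$ increases by exactly $h$. Therefore
\[ d_i\big(p_i,\sigma(t)\big)-d_i\big(p_i,\sigma(t-h)\big)>(1-\delta_j^2)h . \]
This means that $t$ belongs to the set $U_{\delta_j}$ formed with $u=d_i(p_i,\cdot)$.

If $\ve$ is small, these times $t$ have measure at least $\kappa L/2$.
Hence a single $p\in P$ satisfies
\[ |U_{\delta_j}\cap(0,\kappa L)|\ge\frac{\kappa L}{2J}. \]
Apply Proposition~\ref{pr:key} to $F_i/\rho_p$, with $t_1$ corresponding to $\kappa L$.
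Both alternatives are invariant under scaling.
By \eqref{eq:j} and \eqref{eq:bad}, alternative (B) would bound the same measure by
$\kappa L/(4J)+C\ve L\delta_j^{-3}$.
This is impossible when $\ve$ is small. So (A) holds: for some $a<\kappa L$,
\[ d_i(p_i,y)-d_i\big(p_i,\sigma(a)\big)\ge(1-\delta_0^2)(L-a)\ge\frac34\ell . \]
For large $i$, the point $\sigma(a)$ is within $\ell/20$ of $x$, and $y$ is within $\ell/20$ of $x_0$.
Let $i\to\infty$ along a subsequence on which $p$ is constant.
We obtain $d_p(x_0)-d_p(x)\ge\ell/2$.
\end{proof}

\subsection{Proof of the theorem}

\emph{Rectifiability.}
Let $(U,\varphi)$ be a chart of dimension $k$.
At almost every $x_0\in U$, the functions $d_p$ in Proposition~\ref{pr:sep} satisfy \eqref{eq:diff}. Therefore
\[ \liminf_{x\to x_0}\frac{|\varphi(x)-\varphi(x_0)|}{\hd(x,x_0)}>0 . \]
So almost all of $U$ is covered by the Borel sets
\[ U_m:=\big\{x_0\in U \bigm| |\varphi(x)-\varphi(x_0)|\ge\hd(x,x_0)/m\ \text{ for all }x\in B(x_0,1/m)\big\}. \]
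Cut each $U_m$ into countably many Borel pieces of diameter less than $1/m$.
On each piece $U'$ the map $\varphi$ is bi-Lipschitz.
By \cite{DMR}, $\varphi_\#(\fm|_{U'})$ has a density $\vartheta$ with respect to the Lebesgue measure.
This proves (i), with $k$ depending for the moment on the piece.

\emph{Tangent cones.}
Let $\psi$ be the inverse of $\varphi|_{U'}$.
By Kirchheim's theorem \cite{Ki}, for almost every $a\in\varphi(U')$ there is a norm $\|\cdot\|_a$ on $\R^k$ with
\[ \hd\big(\psi(b),\psi(c)\big)=\|b-c\|_a+o\big(|b-a|+|c-a|\big),\qquad b,c\in\varphi(U'). \]
For $\fm$-almost every $x\in U'$, the point $a=\varphi(x)$ has this property,
is a density point of $\varphi(U')$, and is a Lebesgue point of $\vartheta$ with $0<\vartheta(a)<\infty$.
Also, almost every $x\in U'$ is a density point of $U'$.
Since $\fm$ is doubling, $U'$ is then $o(r)$-dense in $B(x,r)$.
Hence the blow-ups of $X$ at $x$ converge to $(\R^k,\|\cdot\|_a)$ with a multiple of the Lebesgue measure.
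We also see that
\begin{equation}\label{eq:dim}
0<\lim_{r\to0}\frac{\fm(B(x,r))}{r^k}<\infty .
\end{equation}
The Bishop--Gromov inequality gives $\liminf_{r\to0}r^{-N}\fm(B(x,r))>0$, so $k\le N$.

\emph{Constancy of dimension.}
As in \cite{CN}, we compare points along a geodesic.
Suppose that two values $k<k'$ occur on sets of positive measure.
By \eqref{eq:dim}, there are $r_0>0$ and compact sets $A,A'$ of positive measure such that, for all $r\le r_0$,
\[ \fm\big(B(y,r)\big)\ge r^{k+1/3}\quad(y\in A),\qquad
\fm\big(B(z,r)\big)\le r^{k'-1/3}\quad(z\in A'). \]
Choose distinct density points $x\in A$ and $x'\in A'$, and points $x_i,x_i'\in M_i$ converging to them.
For a small $\rho>0$, consider the minimal geodesic $\gamma:[0,1]\to M_i$
from a random point of $B(x_i',\rho)$ to an independent random point of $B(x_i,\rho)$.
Fix $s\in(0,1/3)$, independent of $i$, so small that always
$\gamma(s)\in B(x_i',2\rho)$ and $\gamma(1-s)\in B(x_i,2\rho)$.

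Apply \eqref{eq:MCP} to $F_i$ and to its reverse.
The laws of $\gamma(1-s)$ and $\gamma(s)$ are at most
$C'\fm_i/\fm_i(B(x_i,\rho))$ and $C'\fm_i/\fm_i(B(x_i',\rho))$ respectively,
where $C'$ is independent of $\rho$, $s$ and $i$.
Since $x$ and $x'$ are density points, we can fix $\rho$, and then $s$, so that the following holds.
For every $r>0$ and all large $i$, one of these geodesics has $\gamma(1-s)$ within $r/2$ of $A$
and $\gamma(s)$ within $r/2$ of $A'$.

For small $r$, Proposition~\ref{pr:sec}(i) with $t_+=1$, $t=1-s$ and $\tau=s$ gives
\[ \fm_i\big(B(\gamma(1-s),r)\big)\le C''\,\fm_i\big(B(\gamma(s),r)\big), \]
where $C''$ is independent of $i$ and $r$.
In the limit $i\to\infty$ we obtain $(r/2)^{k+1/3}\le C''(2r)^{k'-1/3}$.
This fails for small $r$, and the proof of the theorem is complete. \qed

\subsection{Proof of the corollary}

Since $M$ is compact, its universal cover $\widetilde M$ and all rescalings of $\widetilde M$
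belong to $\cM(0,N,\Lambda)$ for a single $\Lambda$.
By the Bishop--Gromov inequality, $\pi_1(M)$ has polynomial growth.
By Gromov's theorem \cite{Gr}, it has a torsion-free nilpotent subgroup $\Gamma$ of finite index.
We may assume that $\Gamma$ is nontrivial.
By Pansu's theorem \cite{Pa}, the asymptotic cone of $\Gamma$ is a Carnot group $\mathbb G$ of the same step,
with a Carnot--Carath\'eodory distance.

Let $X$ be a limit of $(\widetilde M,\hd/R_i)$ with $R_i\to\infty$.
Since $\widetilde M$ is quasi-isometric to $\Gamma$, the space $X$ is bi-Lipschitz to $\mathbb G$.
The group $\mathbb G$ is homogeneous and has dilations, so every tangent cone of $X$ is also bi-Lipschitz to $\mathbb G$.
By the theorem, some tangent cone is a finite-dimensional normed space.
Hence the Hausdorff dimension of $\mathbb G$ equals its topological dimension.
If $V_1,V_2,\dots$ are the layers of $\mathbb G$, this says that $\sum_jj\dim V_j=\sum_j\dim V_j$.
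So the step is one, and $\Gamma$ is abelian. \qed

\end{document}
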